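\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newenvironment{pf}
{\medskip\noindent{\it Proof --- \ }}
{\hfill\nobreak$\Box$\par\bigbreak}

\begin{document}

\title[Index of $p$-adic Galois images]{The index of the $p$-adic Galois image of an elliptic curve in terms of the degree}
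\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be any prime, and let $E$ be an elliptic curve without complex multiplication whose $j$-invariant has degree $d$ over $\Q$. We prove that the projective $p$-adic Galois image of $E$ has index $O_p(d^2)$, unless, up to isogeny and up to bounded index, it is the full inverse image of the normalizer of a non-split Cartan subgroup modulo some $p^n$. No height enters the bound. As a consequence, the bound $O_p(d^2)$ holds without exception for the curves that are potentially ordinary or potentially multiplicative at one place above $p$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The following notation is in force in the whole article. We fix a prime $p$, which may be $2$. We write $A\ll B$ when $A\le CB$ for a constant $C$ depending only on $p$, and we call a quantity \emph{bounded} when it is $\ll 1$. We set $K=\PGL_2(\Z_p)$, and $K_n$ is the kernel of reduction modulo $p^n$ on $K$. The Galois group of the maximal extension of $\Q$ unramified outside $p$ and $\infty$ is $G$. We fix an isomorphism $\bar\Q_p\simeq\C$.

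Let $E$ be an elliptic curve over $\bar\Q$ without complex multiplication (for short, \emph{non-CM}). We put $d(E)=[\Q(j(E)):\Q]$. A model of $E$ over $\Q(j(E))$ gives a Galois representation on $T_pE$, whose image in $K$ we call $H(E)$. Up to conjugacy it does not depend on the model. It is open by a theorem of Serre \cite{Se}, and we put $I(E)=[K:H(E)]$.

\par\bigskip

Our question is how fast $I(E)$ can grow with $d(E)$.

Arai \cite{Ar} bounded $I(E)$ for the curves defined over a given number field, and Cadoret and Tamagawa \cite{CT} bounded it in terms of $p$ and $d(E)$. Both proofs rest on Faltings' finiteness theorems for rational points, and give no rate of growth in $d(E)$. The explicit bounds that come from isogeny estimates, such as Lombardo's \cite{Lo}, involve the height of $E$. For the related question of torsion points, the bounds of Merel and Parent (\cite{Me}, \cite{Pa}) are exponential in the degree or worse, and polynomial bounds have long been expected; see \cite{CP}.

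The growth is at least linear. Indeed, take a function of degree $\ll p^m$ on $X_0(p^m)$ which, together with $j$, generates the function field. By Hilbert's irreducibility theorem its rational fibres provide non-CM curves with $d(E)\ll p^m$ and $I(E)\ge p^m$.

We shall prove that the growth is at most quadratic, except possibly for images of one shape, which we now describe. A \emph{Cartan subring} of $M_2(\Z_p)$ is a subring $\OO$ isomorphic to the maximal order of an \'etale quadratic $\Q_p$-algebra. It is \emph{non-split} if this algebra is a field, ramified or not. We have $\OO=\Z_p[\omega]$ with $\omega$ non-scalar modulo $p$, so $\OO/p^n$ is a subring of $M_2(\Z/p^n)$, equal to its own centralizer. Its group of automorphisms has bounded order. Hence the subgroup of $K$ that normalizes $\OO/p^n$ has index $\gg p^{2n}$.

\begin{theorem}\label{main}
Every non-CM elliptic curve $E$ over $\bar\Q$ has one of the following two properties.
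\begin{itemize}
\item[(a)] $I(E)\ll d(E)^2$.
\item[(b)] There are a curve $E'$ linked to $E$ by an isogeny of $p$-power degree, with $d(E')\ll d(E)$, an integer $n\ge1$ and a non-split Cartan subring $\OO$, such that $H(E')$ normalizes $\OO/p^n$ without centralizing it, and $I(E')\ll p^{2n}$.
\end{itemize}
\end{theorem}

In case (b), therefore, $H(E')$ has bounded index in the normalizer of $\OO/p^n$.

\begin{remark}
\begin{itemize}
\item[(i)] If $E$ is defined over a field $F$ of degree $D$, the projective image of $\mathrm{Gal}(\bar F/F)$ has index at most $I(E)D/d(E)$, which is $\ll D^2$ in case (a). That image then contains $K_m$ with $p^m\ll D^2$. Taking commutators and determinants, one gets a polynomial bound for the index in $\GL_2(\Z_p)$ as well.

\item[(ii)] We do not bound $n$ in case (b), so we do not obtain a polynomial bound for all non-CM curves. The theorem reduces such a bound to a polynomial lower bound for the degrees of the non-CM points on the modular curves attached to the normalizers in (b). These are also the groups that remain in Serre's uniformity question over $\Q$; see \cite{BFL} for the shape of the $p$-adic image in that case. Our method only uses newforms of root number $+1$, and cannot see them.

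\item[(iii)] We do not expect the exponent $2$ to be optimal. The constants are not explicit, since they depend on a presentation of the Iwasawa module $\HH$ of \S\ref{completed}. Faltings' theorems on rational points are not used.
\end{itemize}
\end{remark}

We deduce Theorem~\ref{main} from a lower bound for Galois orbits. Let $\NN\subset M_2(\Z_p)$ be the orbit of $\mat0100$ under conjugation by $K$, an action which we write $(h,v)\mapsto hv$. It is stable under multiplication by $\Z_p^\ast$. Its reduction $\NN_n$ modulo $p^n$ has $p^{2n}-p^{2n-2}$ elements.

\begin{theorem}\label{orbit}
Let $E$ be non-CM, $n\ge2$ and $v\in\NN_n$. Assume that the orbit $H(E)v$ contains neither $-v$ nor $(1+p^{n-1})v$. Then
$$d(E)\cdot\#H(E)v\gg p^{2n}.$$
\end{theorem}

Here is an outline of the proof. The pair $(E,v)$ is a point of degree $d(E)\cdot\#H(E)v$ on a modular curve $C_n$ of gonality $\gg p^{2n}$. Derickx, Kamienny, Stein and Stoll \cite[Prop.~7.1]{DKSS} showed how to bound such a degree from below by means of a Hecke correspondence of small degree that kills the Mordell--Weil group. Derickx and Stoll \cite{DS} used this in prime level, assuming conjectures on the scarcity of newforms of excess rank. We follow their argument, but in $p$-power level we can construct the correspondence unconditionally.

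For this we view the Galois representations of all the newforms of $p$-power level and trivial character as members of one family, the completed homology of the modular tower. A recent theorem of Jin \cite{Ji}, combined with Kato's, shows that the Galois cohomology group $H^2$ vanishes for the members of level one and weight divisible by $4$. These members are dense. By semi-continuity, $H^2$ vanishes generically, and in weight $2$ only a bounded number of forms of each relevant type can have positive rank (Prop.~\ref{few}). Their Hecke eigenvalues are then roots of a polynomial whose coefficients are cyclotomic integers with bounded conjugates. Such integers are short sums of roots of unity (compare \cite{Lx}), and on $C_n$ the roots of unity are realized by automorphisms. This gives a correspondence whose degree is bounded independently of $n$ (Prop.~\ref{corr}).

To pass from Theorem~\ref{orbit} to Theorem~\ref{main} we determine, up to bounded index, the shape of an arbitrary compact open subgroup of $\PGL_2(\Q_p)$, and find a small orbit without symmetry for every shape other than the one in (b).

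\par\bigskip

In \S\ref{appl} we apply these results to two classes of curves for which no exception is needed. In particular, $I(E)\ll d(E)^2$ as soon as $E$ fails to be potentially supersingular at one place above $p$ (Theorem~\ref{ord}).

\section{Variation of Galois cohomology in the modular tower}

\subsection{A density lemma}

For even $k\ge2$, let $W_k=\mathrm{Sym}^{k-2}\Q_p^2\otimes\det^{1-k/2}$. This is a self-dual representation of $K$, hence a module over $\Lambda=\Z_p[[K]]$. The next lemma is akin to the faithfulness theorem of \cite{AW} and to the density results of \cite{EP}. We give a direct proof, valid for all $p$.

\begin{lemma}\label{dense}
An element of $\Lambda$ that kills $W_k$ for every $k$ divisible by $4$ is zero.
\end{lemma}

\begin{pf}
The elements of $\Lambda$ are measures on $K$. Let $\CC$ be the closed span, in the Banach space of continuous functions $K\to\Q_p$, of the matrix coefficients of these $W_k$. We must show that $\CC$ is the whole space. It is stable under left and right translations. Let $\Omega\subset K$ be the open and closed set of classes of matrices $\mat abcd$ with $a\in\Z_p^\ast$. It suffices to show that $\CC$ contains the continuous functions on $\Omega$, extended by zero.

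The coordinates $x=b/a$, $y=c/a$, $t=a^2/(ad-bc)$ identify $\Omega$ with $\Z_p^2\times\Z_p^\ast$. The function $t^j$ on $K$ is a coefficient of $W_{2j+2}$, so it lies in $\CC$ for odd $j>0$. As $m\to\infty$, $t^{j+(p-1)p^m}$ tends uniformly to $t^j1_\Omega$. Hence $\CC$ contains the function $\psi(t)$ on $\Omega$ for every odd continuous $\psi:\Z_p^\ast\to\Q_p$.

Differentiating right translation by $\mat10\alpha1$ at $\alpha=0$ gives a derivation $\partial$ with
$$\partial t=2xt,\qquad\partial x=-x^2,\qquad\partial y=1/t.$$
It sends every locally analytic element of $\CC$ into $\CC$. Suppose that, for some $r,s\ge0$, we have $\psi(t)x^ry^s\in\CC$ for all odd continuous $\psi$. Then for $\phi$ odd and locally analytic, $\CC$ contains
$$2t\phi'(t)\,x^{r+1}y^s+\phi(t)\,\partial(x^ry^s).$$
Given $\psi$, choose a set of representatives $t_i$ of $(\Z/p^m)^\ast$ stable under $t\mapsto-t$, and put $\phi(t)=\frac{\psi(t_i)}{2t_i}(t-t_i)$ on $t_i+p^m\Z_p$. This function is odd. As $m\to\infty$, $\phi\to0$ and $2t\phi'\to\psi$ uniformly. So $\psi(t)x^{r+1}y^s\in\CC$. Left translation by $\mat1\alpha01$ raises $s$ in the same way. Thus $\psi(t)x^ry^s\in\CC$ for all $r,s\ge 0$ and all odd $\psi$.

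Finally, for $\psi$ odd and locally constant,
$$\partial\big(\psi(t)x^ry^{s+1}\big)=-r\,\psi(t)x^{r+1}y^{s+1}+(s+1)\,t^{-1}\psi(t)\,x^ry^s.$$
So the last term is in $\CC$, and the functions $t^{-1}\psi(t)$ are dense among the even functions. Therefore $\psi(t)x^ry^s\in\CC$ for every continuous $\psi$, and these functions span a dense subspace of the functions on $\Omega$.
\end{pf}

\subsection{The family}\label{completed}

Let $Y_n$ be the coarse moduli curve over $\Q$ of elliptic curves with a basis, up to scalars, of their $p^n$-torsion. Let $X_n$ be its compactification and $J_n=\Pic^0(X_n)$. The geometric components of $X_n$ are indexed by $(\Z/p^n)^\ast$ modulo squares, so there are at most four. The completed homology
$$M=\varprojlim_n H_1(Y_n(\C),\Z_p)$$
is a finitely generated $\Lambda$-module, with a commuting continuous action of $G$ coming from \'etale homology; see \cite[\S2]{Em}.

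Let $W$ be a continuous finite-dimensional $\Q_p$-representation of $K$. It defines a local system on the moduli stack $\mathcal Y$ of elliptic curves, and there is a $G$-equivariant isomorphism
\begin{equation}\label{control}
(M\otimes W)_K\simeq H_1(\mathcal Y_{\bar\Q},W).
\end{equation}
Indeed, by the Hochschild--Serre spectral sequence \cite[Theorem 2.1.5]{Em}, the kernel and cokernel are controlled by $H_2$ and $H_1$ of $K$ with coefficients in the finite-dimensional space $W\otimes\varprojlim H_0(Y_n(\C),\Z_p)$. These vanish by Lazard's comparison with Lie algebra homology and Whitehead's lemmas for $\mathfrak{sl}_2$.

Let $G'=G$ if $p$ is odd, and let $G'$ be the subgroup fixing $\Q(\sqrt{-1})$ if $p=2$. The group $G'$ has $p$-cohomological dimension at most $2$, and its cohomology with coefficients in a finite $p$-group is finite. So $H^2(G',-)$ is right exact on pro-$p$ modules and takes pro-$p$ values. We put
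$$\HH=H^2(G',M)_{G/G'}.$$
The group $K_2$ is uniform, so $\Lambda_2=\Z_p[[K_2]]$ is a local Noetherian domain. If $\mathfrak m$ is its maximal ideal, right exactness shows that $H^2(G',M)/\mathfrak m=H^2(G',M/\mathfrak mM)$, which is finite. By Nakayama's lemma $\HH$ is finitely generated. Applying right exactness to a finite presentation of a lattice in $W$, inverting $p$ and using (\ref{control}), we get
\begin{equation}\label{fibre}
(\HH\otimes W)_K\simeq H^2\big(G,H_1(\mathcal Y_{\bar\Q},W)\big).
\end{equation}

\subsection{Generic vanishing}

For a newform $f$ of weight $k$ and trivial character, let $V_f$ be its Galois representation over $\bar\Q_p$, in the Tate twist of motivic weight $-1$. Thus $V_f^\ast(1)\simeq V_f$. We use the following results.
\begin{itemize}
\item[(J)] If $f$ has level one and $4\mid k$, then $L(f,k/2)\ne0$ (Jin \cite[Theorem 1]{Ji}).
\item[(K)] If $L(f,k/2)\neq0$, then $H^1_f(\Q,V_f)=0$ (Kato \cite[Theorem 14.2]{Ka}).
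\item[(S)] $H^2(G,\Q_p(i))=0$ for $i\ge2$ (Soul\'e \cite{So}).
\item[(H)] If $N$ is a finitely generated torsion $\Lambda_2$-module, then $\dim N_{K_n}\otimes\Q_p=O(p^{2n})$, with a constant depending on $N$ (Harris \cite[Theorem 1.10]{Ha}). See \cite[Theorem 2.1]{CE}, where it is used to bound multiplicities of automorphic forms.
\end{itemize}

\begin{prop}\label{generic}
The $\Lambda_2$-module $\HH$ is torsion, and $\dim H^2(G,V_pJ_n)\ll p^{2n}$.
\end{prop}

\begin{pf}
Let $4\mid k$. By Eichler--Shimura theory, the constituents of $H_1(\mathcal Y_{\bar\Q},W_k)\otimes\bar\Q_p$ are $\bar\Q_p(k/2)$ and the $V_f$ for $f$ of level one and weight $k$. For such an $f$, the map $H^1(G,V_f)\to H^1(\Q_p,V_f)$ is injective by (J) and (K). By Poitou--Tate duality, $H^2(G,V_f)$ embeds in $H^2(\Q_p,V_f)=H^0(\Q_p,V_f)^\ast$. This space is zero, since $V_f$ is crystalline at $p$ with Frobenius eigenvalues of weight $-1$. With (S) and (\ref{fibre}) we obtain $(\HH\otimes W_k)_K=0$. In other words, $\mathrm{Hom}_\Lambda(\HH,W_k)=0$.

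If $\HH$ were not torsion, there would be a non-zero $\Lambda_2$-linear map $\HH\to\Lambda_2$, hence by Frobenius reciprocity a non-zero $\Lambda$-linear map $\HH\to\Lambda$. For $4\mid k$ and $w\in W_k$, its composite with $\Lambda\to W_k$, $\mu\mapsto\mu w$, is zero. So its image kills all these $W_k$, which contradicts Lemma~\ref{dense}.

Now take $W=\Q_p[K/K_n]$ in (\ref{fibre}). By (H), $H^2(G,H_1(Y_n(\C),\Q_p))$ has dimension $\ll p^{2n}$, and $H^2(G,V_pJ_n)$ is a quotient of it.
\end{pf}

\subsection{A finiteness result in weight two}

From now on, \emph{newform} means newform of weight $2$, trivial character and $p$-power level. For such an $f$, let $\pi_f$ be its local component at $p$, and $A_f$ its abelian variety. With the actions of $K$ and of the Hecke operators, we have
\begin{equation}\label{dec}
V_pJ_n\otimes\bar\Q_p=\bigoplus_f\pi_f^{K_n}\otimes V_f,\qquad
J_n(\Q)\otimes\C=\bigoplus_f\pi_f^{K_n}\otimes\big(A_f(\Q)\otimes_{\Z[f]}\C\big),
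\end{equation}
where $\Z[f]$ is the ring of Hecke eigenvalues of $f$.

Let $n\ge5$, and let $\Xi_n$ be the set of odd primitive characters of $(\Z/p^n)^\ast$. The order of each $\chi\in\Xi_n$ is divisible by $p^{n-2}$. We say that $f$ has \emph{type $\chi$} if $\pi_f$ is a principal series $\pi(\nu,\nu^{-1})$ with $\nu|_{\Z_p^\ast}=\chi^{\pm1}$. Let $\FF_\chi$ be the set of newforms of type $\chi$ such that $A_f(\Q)$ is infinite. For $\sigma\in\mathrm{Gal}(\bar\Q/\Q)$ we have $\sigma\FF_\chi=\FF_{\sigma\chi}$.

\begin{prop}\label{few}
There is an integer $B$, depending only on $p$, such that $\#\FF_\chi\le B$ for all $n\ge5$ and all $\chi\in\Xi_n$.
\end{prop}

\begin{pf}
Let $f$ have type $\chi$. Its local root numbers are $-1$ at infinity and $\chi(-1)=-1$ at $p$, so its root number is $+1$. It has no complex multiplication. Otherwise the quadratic character $\eta$ of the CM field would be ramified exactly at $p$, and $\pi_f\simeq\pi_f\otimes\eta_p$ would give $\nu^2=\eta_p$, so $\chi^4=1$.

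For a non-CM newform of weight $2$ and trivial character, and for every prime $p$, Nekov\'a\v r has proved that $\dim H^1_f(\Q,V_f)$ has the parity of the analytic rank \cite[Theorem 1.4]{Ne}. So if $f\in\FF_\chi$, then $\dim H^1(G,V_f)\ge2$. Tate's Euler characteristic formula reads $\dim H^1(G,V_f)=1+\dim H^2(G,V_f)$. Hence $H^2(G,V_f)\neq0$.

This applies to all the conjugates $\sigma\chi$. They give $\gg p^n$ pairwise disjoint sets $\FF_{\sigma\chi}$ of the same cardinality, and $\dim\pi_f^{K_n}=p^n+p^{n-1}$ for each of their elements. By (\ref{dec}) and Prop.~\ref{generic}, $p^n\cdot p^n\cdot\#\FF_\chi\ll p^{2n}$.
\end{pf}

\section{Points of small degree on the curves $C_n$}

\subsection{The curves}

Let $n\ge5$, and let $C_n$ be the quotient of $X_n$ by the group of upper unipotent matrices, which is the stabilizer of $\mat0100$ in $K/K_n$. Its non-cuspidal geometric points are the pairs $(E,v)$, where $v$ is an endomorphism of $E[p^n]$ whose matrix lies in $\NN_n$. We put $J=\Pic^0(C_n)$.

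The group $\Delta=(\Z/p^n)^\ast$ acts on $C_n$ over $\Q$ by $\langle a\rangle(E,v)=(E,av)$. This is the action of the diagonal torus of $K$. The squares in $\Delta$ preserve each geometric component.

We fix $\ell\in\{3,5\}$ different from $p$. The Hecke correspondence $T_\ell$ sends $(E,v)$ to the sum of the points $(E',\varphi v\varphi^{-1})$ over the $\ell+1$ isogenies $\varphi:E\to E'$ of degree $\ell$. It commutes with $\Delta$. Parts (ii) and (iii) below are the analogues of \cite[Prop.~2.3 and 2.4]{DKSS}.

\begin{lemma}\label{basic}
\begin{itemize}
\item[(i)] Every geometric component of $C_n$ has gonality $\gg p^{2n}$.
\item[(ii)] The operator $T_\ell-\ell-1$ kills the torsion subgroup of $J(\Q)$.
\item[(iii)] A non-zero polynomial in $T_\ell$ is injective on the space of divisors with complex coefficients supported on non-cuspidal non-CM points.
\item[(iv)] For $\chi\in\Xi_n$, the operator $\prod_{f\in\FF_\chi}(T_\ell-a_\ell(f))$ kills the $\chi$-eigenspace of $\Delta$ in $J(\Q)\otimes\C$.
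\end{itemize}
\end{lemma}

\begin{pf}
(i) Each component is the modular curve of a congruence subgroup of index at least $\#\NN_n/4$ in $\mathrm{PSL}_2(\Z)$. By Abramovich \cite{Ab}, the gonality is at least $7/800$ times the index.

(ii) The variety $J$ has good reduction at $\ell$, and its rational torsion injects into $J(\F_\ell)$ because $\ell$ is odd. Since scalars act trivially on level structures, the Eichler--Shimura relation says that $T_\ell$ reduces to the sum of Frobenius and Verschiebung. This sum acts on $J(\F_\ell)$ as $1+\ell$.

(iii) The graph of $\ell$-isogenies between non-CM curves is a disjoint union of $(\ell+1)$-regular trees. The same holds for its covering graph whose vertices are the pairs $(E,v)$, and $T_\ell$ is the adjacency operator of the latter. It suffices to treat $T_\ell-\alpha$ with $\alpha\in\C$, on one tree. Given a divisor $D\neq0$, choose a root, and a point $P$ of the support of $D$ farthest from it. At a neighbour of $P$ that is farther still, $(T_\ell-\alpha)D$ has the same coefficient as $D$ has at $P$.

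(iv) By (\ref{dec}) it suffices to prove that $f$ has type $\chi$ whenever $\pi_f$ contains a non-zero vector on which the matrices $\mat abcd$ with $p^n\mid c$ act by $\chi(a/d)$. Extend $\chi$ to $\Q_p^\ast$. Then $\pi_f\otimes\chi^{-1}$ has conductor exponent at most $n$. Its central character $\chi^{-2}$ has conductor exponent $n$ if $p$ is odd, and $n-1$ if $p=2$. The conductor exponent of a special or supercuspidal representation is at least twice that of its central character (cf.~\cite[Prop.~3.4]{Tu}). So $\pi_f$ is a principal series $\pi(\nu,\nu^{-1})$. The conductor exponents of $\nu\chi^{-1}$ and $\nu^{-1}\chi^{-1}$ have sum at most $n$, and one of them is at least that of $\chi^2$. Hence the other is $0$; for $p=2$, note that no character has conductor exponent $1$.
\end{pf}

\subsection{A correspondence of bounded degree}

For $\chi\in\Xi_n$ we define a monic polynomial of degree $B$ by
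$$P_\chi(X)=X^{B-\#\FF_\chi}\prod_{f\in\FF_\chi}(X-a_\ell(f))=\sum_{j=0}^Bc_j(\chi)X^j.$$

\begin{prop}\label{corr}
There is a correspondence
$$R=\sum_{j=0}^B\sum_{a\in\Delta}b_j(a)\langle a\rangle T_\ell^j,\qquad b_j(a)\in\Z,\qquad\sum_{j,a}|b_j(a)|\ll1,$$
which acts on the $\chi$-eigenspace of $\Delta$ as $(p-1)p^2P_\chi(T_\ell)$ if $\chi\in\Xi_n$, and as $0$ for every other character $\chi$ of $\Delta$.
\end{prop}

\begin{pf}
Put
$$b_j(a)=p^{3-n}\sum_{\chi\in\Xi_n}c_j(\chi)\chi(a)^{-1}.$$
The assertion on eigenspaces follows from the orthogonality of characters, since $p^{3-n}\#\Delta=(p-1)p^2$.

The $c_j(\chi)$ are algebraic integers with $c_j(\sigma\chi)=\sigma c_j(\chi)$. So $c_j(\chi)\in\Z[\chi]$, and the sum above is a sum of traces from the rings $\Z[\chi]$ to $\Z$. If $p^r$ divides $m$, all traces from $\Z[\zeta_m]$ are divisible by $p^{r-1}$. Taking $r=n-2$, we see that $b_j(a)\in\Z$.

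Since $|a_\ell(f)|\le2\sqrt\ell$, we have $|c_j(\chi)|\le(1+2\sqrt\ell)^B$. Integrality and Parseval's identity give
$$\sum_a|b_j(a)|\le\sum_ab_j(a)^2=p^{6-2n}\,\#\Delta\sum_{\chi\in\Xi_n}|c_j(\chi)|^2\le p^6(1+2\sqrt\ell)^{2B}.$$
\end{pf}

\subsection{Proof of Theorem~\ref{orbit}}

We may assume $n\ge5$. Let $D$ be the sum of the Galois conjugates of the point $(E,v)$ of $C_n$. Since $\mathrm{Aut}(E)=\{\pm1\}$ acts trivially on $\NN_n$, this divisor has degree $d(E)\cdot\#H(E)v$, and its stabilizer in $\Delta$ is
$$\Delta_D=\{a\in\Delta:\ av\in H(E)v\}.$$
By hypothesis $\Delta_D$ contains neither $-1$ nor $1+p^{n-1}$. A group is never the union of two proper subgroups, so some character $\chi_0$ of $\Delta/\Delta_D$ is non-trivial at both elements. This means that $\chi_0\in\Xi_n$. Write $D_\chi$ for the $\chi$-component of $D$. The distinct translates $\langle a\rangle D$ have disjoint supports, so $D_{\chi_0}\ne0$.

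For $\chi\in\Xi_n$ we have $\chi^2\ne1$. So $D_\chi$ has degree zero on every geometric component, and defines a class in the $\chi$-eigenspace of $J(\Q)\otimes\C$. By Prop.~\ref{corr} and Lemma~\ref{basic}(iv), the integral divisor
$$RD=(p-1)p^2\sum_{\chi\in\Xi_n}P_\chi(T_\ell)D_\chi$$
defines a torsion point of $J(\Q)$. By Lemma~\ref{basic}(ii), $D'=(T_\ell-\ell-1)RD$ is principal on every geometric component. By Lemma~\ref{basic}(iii), its $\chi_0$-component is not zero.

The sum of the absolute values of the coefficients of $D'$ is $\ll\deg D$, by Prop.~\ref{corr}. So some component of $C_n$ carries a non-constant function of degree $\ll\deg D$. Lemma~\ref{basic}(i) gives $\deg D\gg p^{2n}$. \hfill$\Box$

\section{Proof of Theorem~\ref{main}}

For a vertex $x$ of the Bruhat--Tits tree of $\PGL_2(\Q_p)$, let $M_x$ be the corresponding maximal order of $M_2(\Q_p)$. If $x$ and $x'$ are neighbours, then $pM_x\subset M_{x'}$. We give $K$ volume $1$ in $\PGL_2(\Q_p)$. The stabilizer of $x$ in a subgroup $\GG$ is written $\GG_x$.

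\subsection{The shape of a compact open subgroup}

\begin{lemma}\label{shape}
Let $\GG$ be a compact open subgroup of $\PGL_2(\Q_p)$. There are a vertex $x$, a Cartan subring $\OO=\Z_p[\omega]$ of $M_x$, integers $2\le a\le b$, and a subgroup $U$ of bounded index in $\GG$, with the following properties.
\begin{itemize}
\item[(i)] $\vol(\GG)\gg p^{-2(a+b)}$.
\item[(ii)] Every element of $U$ has a representative in $1+p^a\OO+p^bM_x$. In particular $U\subset\GG_x$.
\item[(iii)] $p^{a+4}g\omega g^{-1}\in\OO+p^bM_x$ for every $g\in\GG$.
\item[(iv)] If $\OO$ is split, no element of $\GG_x$ exchanges the two eigenlines of $\OO/p$.
\end{itemize}
\end{lemma}

\begin{pf}
We first replace $\GG$ by a lattice, using a construction of Pink \cite{Pi}. Being compact, $\GG$ fixes a point $o$ of the tree, which is a vertex or the midpoint of an edge. The elements of $\GG$ that fix all the vertices within distance $4$ of $o$ form an open normal subgroup $U_0$ of bounded index. After conjugation we have $U_0\subset K_3$. The group
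$$\Gamma=\SL_2(\Z_p)\cap\big(1+p^2M_2(\Z_p)\big)$$
injects into $K$ and its image contains $K_3$, so we view $U_0$ inside $\Gamma$.

Write $g\in\Gamma$ as $\tau(g)+\theta(g)$, with $\tau(g)$ scalar and $\theta(g)$ of trace zero. Then $\tau(g)\equiv1\pmod{p^3}$ and $\tau(g)^2=1+\theta(g)^2$. The map $\theta$ is a bijection of $\Gamma$ onto $p^2\mathfrak{sl}_2(\Z_p)$, and it carries Haar measure to Haar measure because $|\tau|=1$. Moreover
\begin{equation}\label{theta}
\theta(gh)=\tau(h)\theta(g)+\tau(g)\theta(h)+\tfrac12[\theta(g),\theta(h)].
\end{equation}
Let $L$ be the $\Z_p$-span of $\theta(U_0)$. It is a lattice in $\mathfrak{sl}_2(\Q_p)$, stable under conjugation by $\GG$ and, by (\ref{theta}), under $\frac12[\ ,\ ]$.

By (\ref{theta}) again, $U^{(r)}=\theta^{-1}(p^rL)$ is a group for $r\ge0$, and $[U^{(r)}:U^{(r+1)}]=p^3$. For $r\ge1$, $\theta$ induces an isomorphism $U^{(r)}/U^{(r+1)}\simeq p^rL/p^{r+1}L$. For $g\in\Gamma$, $\theta(g^p)$ is a unit multiple of $p\,\theta(g)$. So the $p^r$-th powers of the elements of $U_0$ generate $U^{(r)}/U^{(r+1)}$ for every $r\geq 1$. Since $U_0$ is closed,
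$$U^{(1)}\subset U_0\subset U^{(0)}.$$
Therefore $U=U^{(3)}$ has bounded index in $\GG$, and $\vol(\GG)\gg\vol(L)$.

Next we diagonalize the quadratic form $\xi\mapsto\xi^2$ on $L$. There are pairwise orthogonal, that is anticommuting, elements $\xi_1,\xi_2,\xi_3$ which span $L$ if $p$ is odd, and a sublattice of index at most $2$ if $p=2$. Write $\xi_i=p^{a_i}\eta_i$, where the scalar $\eta_i^2$ has valuation $0$ or $1$, and order them so that $a_1\le a_2\le a_3$. Put $a=a_1$ and $b=a_2$. We have $a\ge2$, and comparing discriminants gives $\vol(L)\gg p^{-(a_1+a_2+a_3)}$.

The element $\xi_1\xi_2=\frac12[\xi_1,\xi_2]$ lies in $L$ and is orthogonal to $\xi_1$ and $\xi_2$. So $2\xi_1\xi_2\in\Z_p\xi_3$, and squaring gives $a_3\le a+b+2$. This proves (i).

Let $\OO=\Z_p[\omega]$ be the maximal order of $\Q_p[\eta_1]$. The discriminant of $\Z_p[\eta_1]$ is $4\eta_1^2$, so $p\omega\in\Z_p[\eta_1]$. Conjugation by $\eta_2$ preserves $\OO$. Hence $\OO+\OO\eta_2$ is an order, and it is contained in some $M_z$. Since $\eta_3$ is $\eta_1\eta_2$ times a scalar of valuation $0$ or $-1$, we have $p^2L\subset p^a\OO+p^bM_z$. So if $x$ is $z$ or a neighbour of $z$, then
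$$p^3L\subset p^a\OO+p^bM_x.$$
For any such $x$ with $\OO\subset M_x$, this gives (ii), with the representative $1+\theta(g)/\tau(g)$. It also gives (iii), because $p^{a+1}g\omega g^{-1}\in\Z_p+\Z_p\,g\xi_1g^{-1}\subset\Z_p+L$.

If $\OO$ is non-split we take $x=z$. If it is split, the vertices whose order contains $\OO$ form an apartment through $z$. Let $o'$ be the point of this apartment nearest to $o$. We choose $x\ne o'$ on the apartment, equal or adjacent to $z$. The group $\GG_x$ fixes the geodesic from $x$ to $o$, which starts along the apartment. So it fixes one of the two neighbours of $x$ on the apartment. These neighbours correspond to the two eigenlines of $\OO/p$, whence (iv).
\end{pf}

\subsection{Change of curve in the isogeny class}

Let $E$ be non-CM. The $j$-invariants of the curves linked to $E$ by an isogeny of $p$-power degree correspond bijectively to the vertices $x$ of the tree of $\PGL(V_pE)$. Write $E_x$ for the curve attached to $x$. Let $F_0$ be the field fixed by the stabilizer of this set of $j$-invariants in $\mathrm{Gal}(\bar\Q/\Q)$. It is contained in every $\Q(j(E_x))$.

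For $\sigma\in\mathrm{Gal}(\bar\Q/F_0)$, choose an isogeny $E^\sigma\to E$ of $p$-power degree. The composite $V_pE\to V_pE^\sigma\to V_pE$ is well defined up to scalars. We obtain a continuous homomorphism to $\PGL_2(\Q_p)$, whose action on the tree is the Galois action on $j$-invariants. Its image $\GG$ is compact and open. We have $H(E_x)=\GG_x$, so that
$$d(E_x)=[F_0:\Q]\,[\GG:\GG_x],\qquad I(E_x)=[\GG:\GG_x]/\vol(\GG).$$
In particular
\begin{equation}\label{ratio}
I(E_x)/d(E_x)=I(E)/d(E)\quad\text{for every vertex }x.
\end{equation}

We apply Lemma~\ref{shape} to $\GG$, and put $E'=E_x$ and $H=\GG_x$. The index $[\GG:H]$ is bounded, so
\begin{equation}\label{Eprime}
d(E')\ll d(E),\qquad I(E')\ll p^{2(a+b)}.
\end{equation}
By (\ref{ratio}), if $I(E')\ll d(E')^2$ then $E$ has property (a). This is so, in particular, when $b$ is bounded.

\subsection{End of the proof}

We identify $M_x$ with $M_2(\Z_p)$. Write $H=Uh_1\cup\dots\cup Uh_s$ with $s$ bounded, and put $m=b-s$. We may assume $m\ge2$. By Lemma~\ref{shape}(ii), the image of $H$ in $K/K_b$ has at most $sp^{b-a}$ elements.

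For $v\in\NN$ put $\lambda(v)=\tr(\omega v)$. By Lemma~\ref{shape}(ii), $\lambda$ is invariant under $U$ modulo $p^b$. The set $\NN_1$ spans the matrices of trace zero over $\F_p$, and $\omega$ is not scalar modulo $p$. So the set
$$\NN^\ast=\{v\in\NN:\ \lambda(v)\in\Z_p^\ast\}$$
is a non-empty union of fibres of $\NN\to\NN_1$. Its image in $\NN_m$ has at least $p^{2m-2}$ elements.

\medskip
{\bf First case: for some $v\in\NN^\ast$, no element of $Hv$ is congruent to $-v$ modulo $p^m$.}

Among the $s+1$ integers $n$ with $m\le n\le b$, choose one such that none of the $s$ numbers $\lambda(h_iv)-\lambda(v)$ has valuation exactly $n-1$. Modulo $p^n$, the values of $\lambda$ on $Hv$ are the $\lambda(h_iv)$. So the orbit of $v$ in $\NN_n$ does not contain $(1+p^{n-1})v$. It does not contain $-v$ either. Theorem~\ref{orbit} gives
$$d(E')\,s\,p^{b-a}\gg p^{2n}\gg p^{2b}.$$
Thus $d(E')\gg p^{a+b}$, and $I(E')\ll d(E')^2$ by (\ref{Eprime}). So $E$ has property (a).

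\medskip
{\bf Second case: for every $v\in\NN^\ast$, some $h\in H$ satisfies $hv\equiv-v\pmod{p^m}$.}

We claim that a given $g\in K/K_m$ satisfies $gv=-v$ for $\ll p^m$ elements $v\in\NN_m$. If there is one such $v$, we may conjugate it to $\mat0100$, and then $g=\mat{-1}\beta01$ for some $\beta$. The image of any such $v$ is a point $(z:w)$ of $\mathbb P^1(\Z/p^m)$ fixed by $g$, that is, a solution of $w(\beta w-2z)=0$. If $w=1$, there are at most two values of $z$. If $z=1$ and $p\mid w$, the equation forces $w=0$ for $p$ odd. For $p=2$ it reads $4w'(\beta w'-1)=0$ with $w=2w'$. One of $w'$ and $\beta w'-1$ is a unit, so there are again boundedly many solutions. Each fixed point is the image of fewer than $p^m$ elements of $\NN_m$, and the claim follows.

Summing over the image of $H$ in $K/K_m$, we get $p^{2m-2}\ll p^m\cdot sp^{b-a}$. Since $b-m=s$ is bounded, so is $a$. Put $n=b-a-4$. Then $I(E')\ll p^{2n}$ by (\ref{Eprime}), and we may assume $n\ge2$.

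The module $M_2(\Z_p)/\OO$ is torsion-free. So by Lemma~\ref{shape}(iii), for every $h\in H$ there are $\alpha_h,\beta_h\in\Z_p$ with
$$h^{-1}\omega h\equiv\alpha_h+\beta_h\omega\pmod{p^n}.$$
In other words, $H$ normalizes $\OO/p^n$. We also get $\lambda(hv)\equiv\beta_h\lambda(v)\pmod{p^n}$. Take $v\in\NN^\ast$, and $h\in H$ with $hv\equiv-v\pmod{p^m}$. Then $\beta_h\equiv-1\pmod{p^2}$, so $H$ does not centralize $\OO/p^n$.

Suppose that $\OO$ is split. We may then take for $\omega$ an idempotent of rank one. Taking traces gives $2\alpha_h\equiv2\pmod{p^2}$, so $h^{-1}\omega h\equiv1-\omega\pmod p$. Thus $h$ exchanges the two eigenlines of $\OO/p$, against Lemma~\ref{shape}(iv). So $\OO$ is non-split, and $E$ has property (b). \hfill$\Box$

\section{Application to two classes of curves}\label{appl}

The first application needs only Theorem~\ref{orbit}. It covers the curves whose image over $\Q(j(E))$ lies in a Cartan subgroup modulo $p^n$, split or not.

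\begin{cor}
Let $E$ be non-CM. Assume that $H(E)$ centralizes, modulo $p^n$, a matrix $\omega$ which is not scalar modulo $p$. Then $p^n\ll d(E)$.
\end{cor}

\begin{pf}
We may assume $n\ge2$. Choose $v\in\NN_n$ such that $\tr(\omega v)$ is a unit. This function is constant on the orbit of $v$, so the orbit contains no other multiple of $v$. The centralizer of $\omega$ in $K/K_n$ has at most $2p^n$ elements. Theorem~\ref{orbit} gives $d(E)\,p^n\gg p^{2n}$.
\end{pf}

The second removes the alternative (b) from Theorem~\ref{main}, under a local condition at a single place.

\begin{theorem}\label{ord}
Let $E$ be non-CM. Assume that $E$ has potentially good ordinary or potentially multiplicative reduction at some place of $\Q(j(E))$ above $p$. Then $I(E)\ll d(E)^2$.
\end{theorem}

\begin{pf}
We may assume that $E$ has property (b), with $E'$, $n$ and $\OO=\Z_p[\omega]$. By (\ref{ratio}) it suffices to show that $p^n\ll d(E')$.

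The hypothesis passes to $E'$, at some place $w$ of $\Q(j(E'))$. The decomposition group at $w$ stabilizes a line in $V_pE'$, and inertia acts on the quotient by a character of finite order with values in $\Z_p^\ast$. The determinant is the cyclotomic character, which maps inertia onto a subgroup of index at most $d(E')$ in $\Z_p^\ast$. So the image of inertia contains a matrix $g$ whose eigenvalues lie in $1+p^2\Z_p$ and have a difference of valuation $r$, with $p^r\ll d(E')$.

The centralizer of $\OO/p^n$ has bounded index in its normalizer. After replacing $g$ by a bounded power, which changes $r$ by a bounded amount, we have $g\equiv\alpha+\beta\omega\pmod{p^n}$.

Suppose $n>r$. Since $g$ is not scalar modulo $p^{r+1}$, the valuation of $\beta$ is at most $r$. A primitive eigenvector of $g$ is then an eigenvector of $\omega$ modulo $p^{n-r}$, so the characteristic polynomial of $\omega$ has a root modulo $p^{n-r}$. But this polynomial is either irreducible modulo $p$ or a translate of an Eisenstein polynomial, and it has no root modulo $p^2$. Hence $n\le r+1$ in all cases, and $p^n\ll d(E')$.
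\end{pf}

\end{document}
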